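\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\vep}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{The critical cone in competing first-passage percolation\\ in two and three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Two infections spread on $\Z^d$ through the same i.i.d.\ continuous passage times. One starts at the origin, and the other occupies the rest of a cone with its tip there. Benjamini predicted that the first can survive exactly when the cone is smaller than a half-space. We prove this for $d=2$ and $d=3$, for every direction of the cone, with no assumption on the asymptotic shape and no moment condition. For $d\ge4$ we prove it for cones along an axis or a main diagonal, and we prove the non-survival half for all directions. The main step is a regularity theorem for the asymptotic shape: it has no conical points in any dimension, and for $d=3$ its normals at points of differentiability are dense in the sphere.
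\end{abstract}

\section{Introduction}

In the two-type Richardson model of H\"aggstr\"om and Pemantle~\cite{HP98}, two infections compete for the sites of $\Z^d$, and each site keeps the type that reaches it first. Deijfen and H\"aggstr\"om~\cite{DH07} let one type start from a single site and the other from an infinite set. At equal rates, the single site can survive against a coordinate half-line but not against a coordinate half-space. Antunovi\'c and Procaccia~\cite{AP17} extended the second statement to other passage times. Between these two cases lie the cones. In a question recorded in~\cite{DH07}, Benjamini suggested that survival in the plane is possible against every cone smaller than a half-plane.

Ahlberg, Deijfen and Sfragara~\cite{ADS26} confirmed this on $\Z^2$ under two hypotheses. The minimum of four passage times should have a finite second moment, and the asymptotic shape should have a tangent line orthogonal to the axis of the cone. We remove both hypotheses, and we prove the same statement on $\Z^3$.

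\subsection{Spatial growth and competition}

Let $d\ge2$, and give the edges of $\Z^d$ i.i.d.\ weights $\omega_e$ with a continuous distribution on $[0,\infty)$. Nothing else is assumed about the weights in this paper. The passage time $T(\gamma)$ of a nearest-neighbor path is the sum of its weights, and $T(x,y)$ is the least passage time of a path from $x$ to $y$. Almost surely the minimum is attained by a unique path, the {\bf geodesic}, and $T(x,z)\ne T(y,z)$ whenever $x\ne y$.

For a unit vector $\theta$ and $\alpha\in[0,\pi]$, let
$$
\cC_\alpha^\theta:=\{x\in\R^d:-x\cdot\theta\ge|x|\cos\alpha\}.
$$
Type~2 starts at the origin, and type~1 starts at all other lattice points of $\cC_\alpha^\theta$. Type~2 then captures the sites $z$ such that $T(0,z)<T(y,z)$ for every initial type~1 site $y$. It {\bf survives} if there are infinitely many such sites, and we denote this event by $G_{\theta,\alpha}$.

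\begin{theorem}\label{thm:main}
Let the passage-time distribution be continuous.
\begin{enumerate}[\quad(a)]
\item For every $d\ge2$, every $\theta$ and every $\alpha\ge\pi/2$, we have $\PP(G_{\theta,\alpha})=0$.
\item For $d\in\{2,3\}$, every $\theta$ and every $\alpha<\pi/2$, we have $\PP(G_{\theta,\alpha})>0$. The same holds for $d\ge4$ if $\theta$ is parallel to a coordinate axis or to a vector $(\pm1,\ldots,\pm1)$.
\end{enumerate}
\end{theorem}

We have not been able to prove part~(b) for all $\theta$ when $d\ge4$. Remark~\ref{rem:high} reduces that case to a lower bound on the fluctuations of $T$.

\subsection{Competition and the asymptotic shape}

There is a norm $\mu$ on $\R^d$ such that $T(0,nx)/n\to\mu(x)$ in probability for $x\in\Z^d$; see Section~\ref{sec:prelim}. Its unit ball $\cA$ is the {\bf asymptotic shape}. Let $\cA^*$ be the convex body of linear functionals $\rho$ with $\rho\le\mu$. For each $\theta$, exactly one positive multiple of $x\mapsto\theta\cdot x$ lies on $\partial\cA^*$. We call it $\rho_\theta$, and set
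$$
k(\theta):=\dim\{\zeta:\rho_\theta\pm s\zeta\in\cA^*\text{ for some }s>0\}.
$$
This is the dimension of the smallest face of $\cA^*$ that contains $\rho_\theta$. Thus $k(\theta)=0$ means that $\rho_\theta$ is an extreme point, and $\cA$ is differentiable if and only if $k\equiv0$. The largest possible value, $d-1$, corresponds to a {\bf conical point} of $\cA$, that is, a boundary point whose cone of normals has non-empty interior.

\begin{theorem}\label{thm:shape}
Let the passage-time distribution be continuous.
\begin{enumerate}[\quad(a)]
\item For every $d\ge2$ and every $\theta$, we have $k(\theta)\le d-2$. That is, $\cA$ has no conical points. In particular, $\cA$ is differentiable when $d=2$.
\item For every $d\ge3$ and Lebesgue-almost every $\theta$, we have $k(\theta)\le d-3$.
\end{enumerate}
\end{theorem}

Differentiability in the plane was proved for Gamma distributed weights in a recent manuscript of OpenAI~\cite{O26}. Combined with~\cite{ADS26}, this answers Benjamini's question on $\Z^2$ for such weights. Janjigian, Rassoul-Agha and Sepp\"al\"ainen~\cite{JRS26a} adapted the proof to planar last-passage percolation with general weights under moment conditions, and they expect the same extension in first-passage percolation. A further improvement of~\cite{O26} is mentioned in~\cite[Section~1.4]{JRS26b}. We have not seen that work, and the planar case of Theorem~\ref{thm:shape} may overlap with it. We know of no earlier result like Theorem~\ref{thm:shape} for $d\ge3$.

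Three devices in our proof appear already in the planar argument of~\cite{O26}: trials in parallel strips that are joined at almost no cost (our Lemma~\ref{lma:fast}), a change of measure (our Proposition~\ref{prop:short}, in a form that needs no density), and a count of disjoint witnesses through the BK inequality. The new difficulty for $d\ge3$ is that a ridge of $\cA$ confines paths in some directions only. In the remaining directions a path has too many places to go for a union bound. We deal with this by measuring distance with a convex body of nearly maximal volume whose points can all be reached cheaply.

Section~\ref{sec:prelim} gives the passage-time estimates that replace moment conditions, and Section~\ref{sec:shape} proves Theorem~\ref{thm:shape}. Parts (b) and (a) of Theorem~\ref{thm:main} are proved in Sections~\ref{sec:survival} and~\ref{sec:flat}, respectively.

\section{Passage times without moments}\label{sec:prelim}

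We write $B(x,r)$ for the closed Euclidean ball, and $B(r):=B(0,r)$. A path lies in a set if its vertices do. The positive constants $c$ and $C$ may change from line to line.

Let $\omega_{\min}$ be the infimum of the support of the weights. By continuity we may fix $\delta_0>0$ with $\PP(\omega_e\le\omega_{\min}+2\delta_0)\le(12d)^{-2}$. Call an edge {\bf slow} if its weight exceeds $\omega_{\min}+2\delta_0$. Counting paths gives
\begin{equation}\label{eq:slow}
\PP(\text{some self-avoiding $m$-edge path from $0$ has fewer than $m/2$ slow edges})\le e^{-m}.
\end{equation}
In particular, balls in the metric $T$ are almost surely finite.

We regularize $T$ as in~\cite{CT16}. Fix $M_0$ with $\PP(\omega_e\le M_0)$ close to $1$, and let $\cO$ be the infinite cluster of edges of weight at most $M_0$. Let $r_x$ be one plus the diameter of the component of $x$ in $\Z^d\setminus\cO$, with $r_x=1$ if $x\in\cO$. A path from $x$ to $\cO$ first meets $\cO$ inside $B(x,r_x)$. We use two standard facts from highly supercritical percolation; see~\cite[Section~2]{K86} and~\cite{AP96}. First, $r_x$ has an exponential tail. Second, for $s\ge C|y-z|$, the probability that $y$ and $z$ lie in $\cO$ at graph distance more than $s$ in $\cO$ is at most $Ce^{-cs}$. It follows that
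$$
\xi_x:=r_x+\max\{T(y,z):y,z\in\cO\cap B(x,r_x+2)\}
$$
has an exponential tail.

Let $\tilde x$ be the point of $\cO$ nearest to $x$, with ties broken in a translation-invariant way, and put
$$
\tilde T(x,y):=T(\tilde x,\tilde y),\qquad h(x):=\E\tilde T(0,x).
$$
Then $\tilde T$ is a stationary pseudometric, and $\tilde T(x,y)\le\xi_x$ for neighbors $x$ and $y$. By Kingman's theorem, $\tilde T(0,nx)/n$ converges to $\mu(x):=\inf_n h(nx)/n$, and so $T(0,nx)/n$ converges to $\mu(x)$ in probability. By~\eqref{eq:slow}, $\mu$ extends to a norm, and $c|x|\le\mu(x)\le h(x)\le C|x|$.

The second step in the next proof is a version of Alexander's convex hull argument~\cite{A97}.

\begin{lemma}\label{lma:uniform}
We have $h(x)\le\mu(x)+C|x|^{3/4}$. Moreover, for each $\delta\in(0,1)$ the following holds with probability tending to one as $R\to\infty$: $r_x\le R^\delta$ for all $x\in B(R)$, and
$$
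|T(x,y)-\mu(y-x)|\le R^\delta|y-x|^{3/4}\quad\text{for all }x,y\in\cO\cap B(R).
$$
\end{lemma}

\begin{proof}
We first show that, with probability tending to one,
\begin{equation}\label{eq:conc}
|\tilde T(x,y)-h(y-x)|\le R^\delta|y-x|^{1/2}\quad\text{for all lattice points }x,y\in B(R).
\end{equation}
Let $M=R^{\delta/3}$, and let $T_M$ be the metric with weights $\min(\omega_e,M)$. For $x\ne y$, let $f$ be the least truncated passage time among self-avoiding paths from $x$ to $y$ with at most $m=\lceil CM|y-x|\rceil$ edges. This is a concave, $\sqrt m$-Lipschitz function of independent variables in $[0,M]$. By Talagrand's inequality~\cite{T95}, it deviates from its median by more than $s$ with probability at most $4\exp(-cs^2/(M^2m))$. We take $s=M^2|y-x|^{1/2}$.

Since $T_M(x,y)\le dM|y-x|$, \eqref{eq:slow} shows that the following holds outside an event of probability $e^{-R^c}$. All $T_M$-geodesics between points of $B(2R)$ obey the above bound on the number of edges, so that $f=T_M(x,y)$, and $\xi_z<M$ for all $z\in B(R^2)$. Consider such a geodesic between two points of $\cO$. Its part between two consecutive visits to $\cO$ has both ends in some ball $B(z,r_z)$. That part has truncated time at most $\xi_z<M$, so it contains no truncated edge. Hence $T_M(\tilde x,\tilde y)=\tilde T(x,y)$, and $|\tilde T(x,y)-f|\le CM^2$. Thus $\tilde T(x,y)$ is within $CM^2|y-x|^{1/2}$ of the median of $f$, outside an event of probability $e^{-R^c}$. Since $\E\tilde T(x,y)^2\le CR^2$, the same bound holds for its mean. A union bound gives~\eqref{eq:conc}.

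Next, let $\mu_\ell$ be the largest norm that is at most $h$ on $\Z^d\cap B(\ell)$. Then $\mu_\ell\downarrow\mu$ as $\ell\to\infty$. Let $\ell$ be large and $\ell\le|x|\le\ell^2$. Take $R=\ell^3$ and $\delta=1/18$, and fix a configuration in which~\eqref{eq:conc} holds and $r_z\le R^\delta$ on $B(R)$. The geodesic from $\tilde0$ to $\tilde x$ stays in $B(R)$, since leaving would take time $cR$. Cut it at points of $\cO$ into pieces whose displacements have length between $\ell/2$ and $\ell$, except for a shorter last piece. Each full piece takes time at least $c\ell$, so there are at most $C|x|/\ell$ pieces. Applying~\eqref{eq:conc} to the pieces and to the whole path gives
$$
h(x)\ge\mu_\ell(x)-C\ell^{-1/3}|x|.
$$
Therefore $\mu_{\ell^2}\ge(1-C\ell^{-1/3})\mu_\ell$, and iteration gives $\mu_\ell\le(1+C\ell^{-1/3})\mu$.

By Carath\'eodory's theorem, any $x\in\Z^d$ can be written as $\sum_{i\le d}c_iy_i$, where $c_i\ge0$, $y_i\in\Z^d\cap B(\ell)$ and $\sum c_ih(y_i)=\mu_\ell(x)$. Subadditivity yields
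$$
h(x)\le\sum\lfloor c_i\rfloor h(y_i)+C\ell\le\mu(x)+C\ell^{-1/3}|x|+C\ell.
$$
The choice $\ell=|x|^{3/4}$ proves the first claim. Together with~\eqref{eq:conc} for $\delta/2$ and the tail bound on $r_x$, it gives the second.
\end{proof}

\section{Corners and ridges of the asymptotic shape}\label{sec:shape}

Throughout this section we fix $\theta$ with $k:=k(\theta)\ge1$, and write $\rho:=\rho_\theta$. Choose $u$ with $\mu(u)=\rho(u)=1$, and linearly independent functionals $\eta_1,\ldots,\eta_k$ with $\rho\pm\eta_i\in\cA^*$. The seminorm $\eta(x):=\max_i|\eta_i(x)|$ satisfies
$$
\mu\ge\rho+\eta\quad\text{and}\quad\eta(u)=0.
$$
We call $S_t:=\{x:\eta(x)\le t\}$ a {\bf slab}. Events concerning paths in disjoint slabs are independent. The constants $c$ and $C$ may now also depend on $\rho$, $u$ and the $\eta_i$.

For a path $\gamma$ from $x$ to $y$ and $\sigma\in\cA^*$, define the {\bf excess}
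$$
\ex_\sigma(\gamma):=T(\gamma)-\sigma(y-x),\qquad\ex:=\ex_\rho.
$$
Fix an integer $\kappa\ge3$. A vector $v\in\R^d$ is {\bf $t$-cheap} if $|v|\le t^\kappa$ and
$$
\PP\big(\text{some path in $S_t$ from $B(t)$ to $B(v,t)$ has }\ex\le t\big)\ge1/2.
$$
Let $\cK_t$ be the set of $t$-cheap vectors. It increases with $t$ and is contained in $S_{Ct}$. Theorem~\ref{thm:shape} will follow by comparing two statements.

\begin{proposition}\label{prop:long}
For every $\kappa\ge3$ there are arbitrarily large $t$ with $\cK_t\not\subseteq B(t^{\kappa-1})$.
\end{proposition}

\begin{proposition}\label{prop:short}
Suppose that $k\ge d-2$ and that
\begin{equation}\label{eq:curv}
|x-\rho(x)u|^2\le C\mu(x)\big(\mu(x)-\rho(x)\big)\quad\text{for all }x\in\R^d.
\end{equation}
If $\kappa=50d+1$, then $\cK_t\subseteq B(t^{\kappa-1})$ for all large $t$.
\end{proposition}

\subsection{Preliminary lemmas}

Let $\cG_t$ be the event in Lemma~\ref{lma:uniform} with $R=t^{10\kappa}$ and $R^\delta=t^{1/100}$. Put $\Delta(s):=t^{1/50}(s+t)^{3/4}$, and note that $\Delta(s)=o(t)$ for $s=O(t^{6/5})$. On $\cG_t$, for large $t$, every path $\gamma$ from $x$ to $y$ with $x,y\in B(t^{9\kappa})$ satisfies
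\begin{equation}\label{eq:lower}
T(\gamma)\ge\mu(y-x)-\Delta(|y-x|).
\end{equation}
To see this, trim $\gamma$ to the part between its first and last visits to $\cO$. This moves each endpoint by at most $t^{1/100}$. If $\gamma$ avoids $\cO$, then $|y-x|\le t^{1/100}$ and the bound is trivial.

\begin{lemma}\label{lma:glue}
Fix $L$. On $\cG_t$, let $\gamma_0,\ldots,\gamma_m$ be paths, possibly single vertices, where $\gamma_j$ runs from $x_j$ to $y_j$. Suppose that these endpoints lie in $B(t^{8\kappa})$ and that the gaps $g_j:=x_j-y_{j-1}$ satisfy $|g_j|\le Lt$. Then there is a path $\gamma$ from within $o(t)$ of $x_0$ to within $o(t)$ of $y_m$ such that, for every $\sigma\in\cA^*$,
$$
\ex_\sigma(\gamma)\le\sum_{j=0}^m\ex_\sigma(\gamma_j)+\sum_{j=1}^m(\mu-\sigma)(g_j)+(m+1)\,o(t).
$$
It stays within distance $C\max_j|g_j|+o(t)$ of $\bigcup_j\gamma_j$. The terms $o(t)$ do not depend on $m$ or on the paths.
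\end{lemma}

\begin{proof}
Trim each $\gamma_j$ as above, or replace it by the vertex $\tilde x_j$ if it avoids $\cO$. Join consecutive paths by geodesics. The $j$th geodesic takes time at most $\mu(g_j)+o(t)$. By~\eqref{eq:lower}, it cannot travel farther than $C|g_j|+o(t)$.
\end{proof}

We refer to this operation as {\bf gluing}. For each $i$ and each sign, consider $\sigma=\rho\pm a\eta_i$, where $a\ge1$ is maximal subject to $\sigma\in\cA^*$, and write $\eta_\sigma:=\pm\eta_i$. Let $\Sigma$ be the set of these $2k$ functionals. For a path from $x$ to $y$,
\begin{equation}\label{eq:minex}
\ex(\gamma)-\eta(y-x)\ge\min_{\sigma\in\Sigma}\ex_\sigma(\gamma).
\end{equation}
For $\sigma\in\Sigma$, the infimum of $\mu-\sigma$ over $\{\eta_\sigma=1\}$ is zero. Indeed, if it were $c>0$, then $\sigma+c\eta_\sigma\le\mu$, contrary to the maximality of $a$. So for all $A,\vep>0$ there is an $L$ such that, for all large $t$, some $J\in\Z^d$ satisfies
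\begin{equation}\label{eq:jump}
|J|\le Lt,\qquad\eta_\sigma(J)\ge At,\qquad(\mu-\sigma)(J)\le\vep t.
\end{equation}
Such a step leads to a disjoint slab and adds almost nothing to $\ex_\sigma$.

\begin{lemma}\label{lma:fast}
For $\sigma\in\Sigma$ and $A,\vep>0$, as $t\to\infty$,
$$
\PP\big(\text{some path in $S_{At}$ from $B(t)$ to $B(t^{\kappa+1})$ has }\ex_\sigma\le-\vep t\big)\to0.
$$
\end{lemma}

\begin{proof}
Suppose not. Choose $a>0$ such that $\mu-\sigma\le\vep/2$ on $B(a)$. Cover the lattice points of $B(t)$ by boundedly many balls of radius $at$ with lattice centers, and translate. This gives $p,A'>0$ such that, for arbitrarily large $t$, the following event $E$ has probability at least $p$: some path in $S_{A't}$ from $B(at)$ to $B(2t^{\kappa+1})$ has $\ex_\sigma\le-\vep t$. By~\eqref{eq:jump}, choose $J$ of length $O(t)$ with $\eta_\sigma(J)\ge4A't$ and $(\mu-\sigma)(J)\le p\vep t/8$.

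Set $b_0=0$. If the translate of $E$ by $b_j$ occurs, let $\gamma_j$ be a witness, selected using only the weights in $b_j+S_{A't}$. Otherwise let $\gamma_j$ be the single vertex $b_j$. Let $b_{j+1}$ be the endpoint of $\gamma_j$ plus $J$. Since $\eta_\sigma(b_{j+1}-b_j)\ge3A't$, the slabs $b_j+S_{A't}$ are disjoint, and the successes are i.i.d.

With probability tending to one, $\cG_t$ occurs and at least $pN/2$ of the first $N=\lceil t^{4\kappa}\rceil$ trials succeed. Glue these $N$ paths. Each gap equals $J$, up to a vector in $B(at)$ before a success. Since $\mu-\sigma$ is subadditive, the resulting path has
$$
\ex_\sigma\le-\frac{pN}2\cdot\frac{\vep t}2+\frac{Np\vep t}8+o(Nt)=-\frac{p\vep}8Nt+o(Nt).
$$
Its endpoints are $O(t^{5\kappa+1})$ apart. So~\eqref{eq:lower} gives $\ex_\sigma\ge-\Delta(O(t^{5\kappa+1}))=-o(Nt)$, a contradiction.
\end{proof}

Fix a coordinate vector ${\bf e}$ with $\eta({\bf e})>0$. The translates of $S_s$ by multiples of $\lceil Cs\rceil{\bf e}$ are disjoint, if $C$ is large enough.

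\begin{lemma}\label{lma:cheap}
\begin{enumerate}[(a)]
\item For large $t$, the set $\cK_t$ contains $[0,t^{6/5}]u+B(t/2)$.
\item There is a constant $C_1$ such that, for any fixed $m$ and $a_1,\ldots,a_m>0$, and all large $t$,
$$
\cK_{a_1t}+\cdots+\cK_{a_mt}\subseteq\cK_{C_1(a_1+\cdots+a_m)t}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), let $z$ be a lattice point nearest to $su$, where $0\le s\le t^{6/5}$. On $\cG_t$, the geodesic from $\tilde0$ to $\tilde z$ has excess $o(t)$, and by~\eqref{eq:lower} it stays in $B(Ct^{6/5})$. Split it at a vertex $y$ and apply~\eqref{eq:lower} to both parts. Since $\mu-\rho\ge\eta$, we get $\eta(y)=o(t)$. This path is a witness for every $v\in B(su,t/2)$.

For (b), let $v_i\in\cK_{a_it}$, put $a=\sum a_i$, and let $b_i$ be a lattice point nearest to $v_1+\cdots+v_{i-1}$. Translate the event in the definition of cheapness for $v_i$ by $b_i+j\lceil Ca_it\rceil{\bf e}$, for $j=0,1,\ldots$ These translates are independent, so the first index $j_i$ for which one occurs has mean at most~$1$. With probability at least $3/4$ we have $\sum(j_i+1)a_i\le8a$. The $m$ witnesses then lie in $S_{Cat}$, and their gaps have total length at most $Cat$. On $\cG_t$, gluing gives a path in $S_{C_1at}$ from $B(C_1at)$ to $B(\sum v_i,C_1at)$ with excess at most $C_1at$. Finally, $|\sum v_i|\le\sum(a_it)^\kappa\le(at)^\kappa$.
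\end{proof}

\subsection{Proof of Proposition~\ref{prop:long}}

Assume, for a contradiction, that
\begin{equation}\label{eq:contra}
\cK_t\subseteq B(t^{\kappa-1})\quad\text{for all large }t.
\end{equation}
Let $V(t)$ be the supremum of $\vol(Q)$ over convex bodies $Q=-Q$ that have a translate inside $\cK_t$. By Lemma~\ref{lma:cheap}(a), there is a $t_0$ such that
$$
ct^{d+1/5}\le V(t)\le Ct^{d\kappa}\quad\text{for }t\ge t_0.
$$
We will find scales at which $V$ grows more slowly than the lower bound allows.

\paragraph{Choice of scales.} In this paragraph all scales are powers of two that exceed $t_0$. Put $\lambda=d+1/10$ and $\nu=d\kappa+1$. Since $V(s)s^{-\nu}\to0$, there are arbitrarily large $t_1$ that minimize $V(s)s^{-\nu}$ over $s\le t_1$. Since $V(s)s^{-\lambda}\to\infty$, some $\tau\ge t_1$ minimizes $V(s)s^{-\lambda}$ over $s\ge t_1$. As $\nu>\lambda$, these two properties give
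\begin{equation}\label{eq:regular}
V(s)\ge(s/\tau)^\nu V(\tau)\ \text{ for }s\le\tau,\qquad V(s)\ge(s/\tau)^\lambda V(\tau)\ \text{ for }s\ge\tau.
\end{equation}
Let $C_2\ge2C_1$ be a power of two, to be fixed in the proof of Lemma~\ref{lma:thin}. From now on $t$ tends to infinity through the values $\tau/C_2$, with $\tau$ as in~\eqref{eq:regular}. Constants denoted by $C$ do not depend on $C_2$.

For $a\in\{1,\frac12,\frac14,\ldots\}$, choose a symmetric convex body $Q_a$ and a vector $q_a$ with
$$
q_a+Q_a\subseteq\cK_{at}\quad\text{and}\quad\vol(Q_a)\ge V(at)/2.
$$
Then $q_a$ and $Q_a$ lie in $S_{Cat}\cap B(t^{\kappa-1})$. Write $Q:=Q_1$, and let $\|\cdot\|_Q$ be the norm with unit ball $Q$. Lemma~\ref{lma:cheap}(b) and~\eqref{eq:regular} give
\begin{equation}\label{eq:doubling}
\vol(Q+Q_a)\le V(\tau)\le2(C_2/a)^\nu\vol(Q_a).
\end{equation}
Take a maximal family of disjoint translates of $Q_a/4$ with centers in $Q$. By~\eqref{eq:doubling} its size is bounded in $t$, and the corresponding translates of $Q_a/2$ cover $Q$. Hence, for every $\ell$,
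\begin{equation}\label{eq:cover}
\ell Q\text{ is covered by $N(a,\ell)$ translates of $Q_a/2$, where $N(a,\ell)$ does not depend on $t$.}
\end{equation}
Placing disjoint translates of $Q$ along a segment shows that
\begin{equation}\label{eq:segment}
\vol(Q+[0,1]v)\ge\tfrac12\|v\|_Q\vol(Q)\quad\text{for all }v.
\end{equation}
By Lemma~\ref{lma:cheap} we also have $\vol(Q+B(t/2))\le V(\tau)$. So $B(t)\subseteq C_3Q$, where $C_3:=8C_2^\nu$.

We can now extend Lemma~\ref{lma:fast} to starting points anywhere in a dilate of $Q$.

\begin{lemma}\label{lma:fastQ}
Fix $A,\ell,\vep>0$. With probability tending to one, every path in $S_{At}$ from a point $x\in\ell Q$ to a point $y\in B(t^{\kappa+1}/2)$ has $\ex\ge\eta(y-x)-\vep t$.
\end{lemma}

\begin{proof}
Suppose not, and fix a small $a$. By~\eqref{eq:minex} and~\eqref{eq:cover}, along a subsequence there are $\sigma\in\Sigma$ and deterministic points $z$ with the following property. With probability bounded away from zero, some such path $\gamma$ has $\ex_\sigma(\gamma)\le-\vep t$ and starts at a point $x\in z+Q_a$. Put $b=z-q_a$. Then $x-b\in\cK_{at}$, and so $\eta(b)\le(A+C)t$.

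By~\eqref{eq:jump}, choose $J$ of length $O(t)$ with $\eta_\sigma(J)\ge(2A+C+2)t$ and $(\mu-\sigma)(J)\le\vep t/4$. Let $b'$ be a lattice point nearest to $b-J$. The slab $b'+S_{at}$ is disjoint from $S_{At}$. Condition on the weights in $S_{At}$, from which $\gamma$ and $x$ are selected. With probability at least $1/2$, there is a path $\gamma'$ in $b'+S_{at}$ from $B(b',at)$ to $B(b'+x-b,at)$ with $\ex(\gamma')\le at$. It has $\ex_\sigma(\gamma')\le Cat$, and the gap from its endpoint to $x$ is within $Cat$ of $J$.

On $\cG_t$, glue $\gamma'$ to $\gamma$. The result runs from $B(b',t)$ to $B(b',t^{\kappa+1})$ inside $b'+S_{A't}$, for some fixed $A'$. It has
$$
\ex_\sigma\le-\vep t+\vep t/4+Cat+o(t)\le-\vep t/2
$$
if $a$ was chosen small enough. After translation by $-b'$, this contradicts Lemma~\ref{lma:fast}.
\end{proof}

Let $E_\delta$ be the event that some path in $S_{\delta t}$ from $Q$ to $6Q\setminus3Q$ has excess at most $\delta t$. If this event were not rare for small $\delta$, we could use it to enlarge $Q$.

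\begin{lemma}\label{lma:thin}
For every $p>0$ there is a $\delta>0$ such that $\PP(E_\delta)\le p$ for infinitely many of the scales~$t$.
\end{lemma}

\begin{proof}
Suppose that, for each $\delta>0$, we have $\PP(E_\delta)>p$ for all large $t$. Fix $a$, and set
$$
N=N(a,6),\qquad n=\lceil3N^2/p\rceil,\qquad\delta=a/n.
$$
By~\eqref{eq:cover}, there are deterministic points $x_0\in Q$ and $y_0\in6Q\setminus3Q$ such that, with probability at least $p/N^2$, the event $E_\delta$ has a witness from a point of $x_0+Q_a$ to a point of $y_0+Q_a$. Both $x_0$ and $y_0$ lie in $S_{Cat}$, and $v:=y_0-x_0$ satisfies $2\le\|v\|_Q\le7$.

Translate this event by the first $n$ multiples of $\lceil C\delta t\rceil{\bf e}$. The translates are independent, and they depend only on the weights in a slab $S_{Cat}$. With probability at least $1-e^{-3}$ one of them occurs. We then have a path $\gamma$ in $S_{Cat}$ from $x+w$ to $y+w$, where
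$$
\ex(\gamma)\le at,\qquad|w|\le Cat,\qquad x-x_0\in Q_a,\qquad y_0-y\in Q_a.
$$
In particular, the vectors $x-(x_0-q_a)$ and $(y_0+q_a)-y$ are $at$-cheap.

Condition on the weights in this slab $S_{Cat}$. Choose five lattice points $b$ within distance $C'at$ of $x_0-q_a$, such that the slabs $b+S_{at}$ are disjoint from each other and from $S_{Cat}$. With probability at least $31/32$, one of them contains a translated witness for the first cheap vector. Do the same near $y$ for the second. On $\cG_t$, glue these two witnesses to the two ends of $\gamma$. With probability more than $1/2$ we obtain a path in $S_{C''at}$, of excess at most $C''at$, from within $C''at$ of $x_0-q_a$ to within $C''at$ of $y_0+q_a$. Moreover $|v+2q_a|\le9t^{\kappa-1}$, by~\eqref{eq:contra}. After a translation we conclude that, for large $t$,
$$
v+2q_a\in\cK_{C_4at}.
$$
Here $C_4$ does not depend on $a$, $p$ or $C_2$, and we may assume that $C_4\ge2C_1$. Then also $2q_a\in\cK_{C_4at}$.

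We now fix $C_2\ge C_1(C_4+5)$. Let $m=1/a$. Add $m$ vectors from $\{2q_a,v+2q_a\}$ and five vectors from $q_1+Q$. By Lemma~\ref{lma:cheap}(b), $\cK_\tau$ contains a translate of
$$
5Q+\{0,1,\ldots,m\}v\ \supseteq\ Q+[0,m]v.
$$
The set on the right is a translate of a symmetric convex body. So~\eqref{eq:segment} and~\eqref{eq:doubling} give $m\vol(Q)\le V(\tau)\le2C_2^\nu\vol(Q)$, which is false for small $a$.
\end{proof}

\paragraph{Conclusion.} Apply Lemma~\ref{lma:thin} with $p=15^{-d}/2$, fix $\delta$, and keep only the scales with $\PP(E_\delta)\le p$. Let $K$ be a large power of two, and $\ell:=K^{1+1/(20d)}$. We claim that
\begin{equation}\label{eq:claim}
\cK_{Kt}\subseteq\ell Q\quad\text{for large }t.
\end{equation}
This gives $V(Kt)\le K^{d+1/20}V(\tau)$, while~\eqref{eq:regular} gives $V(Kt)\ge(K/C_2)^{d+1/10}V(\tau)$. For large $K$ these bounds are incompatible, so it remains to prove~\eqref{eq:claim}.

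Suppose that $v\in\cK_{Kt}\setminus\ell Q$. With probability at least $1/2-o(1)$, there is a self-avoiding witness $\gamma$ for $v$, and the event in Lemma~\ref{lma:fastQ} occurs with $A=K$ and $\vep=1/m$, where $m:=\lfloor\ell/20\rfloor$. The endpoints of $\gamma$ are at $Q$-distance at least $\ell-2C_3K\ge\ell/2$.

Let $x_0$ be the starting point of $\gamma$, and let $x_j$ be the first vertex after $x_{j-1}$ with $\|x_j-x_{j-1}\|_Q>4$. This distance is at most $5$. Hence $x_1,\ldots,x_m$ exist, and the pieces $\gamma_j$ from $x_{j-1}$ to $x_j$, $j\le m$, lie in $\ell Q$. Splitting $\gamma_j$ at any vertex and applying Lemma~\ref{lma:fastQ} to both parts gives
$$
d_j:=\ex(\gamma_j)+2\vep t\ \ge\ \max_{z\in\gamma_j}\eta(z-x_{j-1})\ \ge0.
$$
The part of $\gamma$ after $x_m$ has excess at least $-\vep t$. Therefore $\sum_{j\le m}d_j\le Kt+3t\le2Kt$. It follows that some run of $n:=\lfloor m/\lceil8K/\delta\rceil\rfloor$ consecutive pieces has $\sum d_j\le\delta t/4$. Each piece of this run has excess at most $\delta t$, and the whole run stays within $\eta$-distance $\delta t/4$ of its starting point.

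We bound the probability that such a run exists. There is a deterministic family of at most $(CK/\delta)^k$ translates $W$ of $S_{\delta t/2}$, one of which must contain the run. For each $W$, fix a maximal set $Z_W\subseteq W\cap\ell Q\cap\Z^d$ whose points are at mutual $Q$-distance more than $1$. It has at most $(2\ell+1)^d$ points, and at most $15^d$ of them are within $Q$-distance $7$ of a given one. For each piece $\gamma_j$ of the run, choose $z_j\in Z_W$ with $\|x_{j-1}-z_j\|_Q\le1$. Then $\|z_{j+1}-z_j\|_Q\le7$, and $\gamma_j$ is a witness for the translate of $E_\delta$ by $z_j$.

These witnesses are edge-disjoint. By the BK inequality (\cite{BK85}; see~\cite{AGH18} for general product spaces), the probability that $n$ given events occur on disjoint sets of edges is at most the product of their probabilities. So the run exists with probability at most
$$
(CK/\delta)^k(2\ell+1)^d(15^dp)^n=(CK/\delta)^k(2\ell+1)^d2^{-n}.
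$$
Since $n\ge c\delta K^{1/(20d)}$, this is less than $1/4$ for large $K$. That contradicts the lower bound $1/2-o(1)$, and proves~\eqref{eq:claim}.\qed

\subsection{Proof of Proposition~\ref{prop:short}}

Suppose that, for arbitrarily large $t$, there is a $v\in\cK_t$ with $n:=|v|>t^{50d}$. With probability at least $1/2-o(1)$, the event $\cG_t$ occurs and there is a self-avoiding witness $\gamma$ for $v$. By~\eqref{eq:slow} we may also require that $\gamma$ has at least $n/4$ slow edges.

By~\eqref{eq:lower}, $\gamma$ stays in $B(Cn)$. Splitting it at a vertex $z$ gives $(\mu-\rho)(z)\le Ct+2\Delta(Cn)\le n^{4/5}$. So by~\eqref{eq:curv}, $\gamma$ lies in
$$
\Lambda:=\big\{z\in\Z^d\cap S_t\cap B(Cn):|z-\rho(z)u|\le Cn^{9/10}\big\}.
$$
Since $d-1-k\le1$, we have $|\Lambda|\le Cn\,t^k\,n^{9(d-1-k)/10}\le Ct^{d-1}n^{1.9}$.

Let $q=n^{-0.97}$. Independently with probability $q$, give each slow edge in $\Lambda$ a new weight, drawn from the weight distribution conditioned to be at most $\omega_{\min}+\delta_0$. The new one-edge law has density $1+O(q)$ with respect to the old one. Hence the likelihood ratio of the two product laws has second moment at most $\exp(Cq^2|\Lambda|)$. Since $q^2|\Lambda|\le Ct^{d-1}n^{-0.04}\to0$, their total variation distance tends to zero.

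With conditional probability tending to one, the change lowers $T(\gamma)$ by at least $\delta_0qn/8\ge2t$. So with probability at least $1/2-o(1)$, under the new law and hence under the old one, some path in $S_t$ from $B(t)$ to $B(t^{\kappa+1})$ has $\ex\le-t$. By~\eqref{eq:minex}, this contradicts Lemma~\ref{lma:fast}.\qed

\subsection{Proof of Theorem~\ref{thm:shape}}

By Propositions~\ref{prop:long} and~\ref{prop:short}, condition~\eqref{eq:curv} cannot hold when $k\ge\max(1,d-2)$. Write $y=x-\rho(x)u$.

If $k=d-1$, then $\eta$ is a norm on the kernel of $\rho$, and $(\mu-\rho)(x)\ge\eta(y)\ge c|y|$. Since $|y|\le C\mu(x)$, this gives~\eqref{eq:curv}. Part (a) follows.

Let $\mu^*$ be the norm with unit ball $\cA^*$. By Alexandrov's theorem, a convex function has a second-order Taylor expansion almost everywhere~\cite{S14}. By homogeneity, $\mu^*$ has one at $\rho=\rho_\theta$ for almost every $\theta$. For such $\theta$, the gradient is $u$, and
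$$
\mu^*(\rho+\zeta)\le1+\zeta(u)+C|\zeta|^2\quad\text{for all }\zeta.
$$
If $y\ne0$, apply this to the functional $\zeta(z)=s\,(z-\rho(z)u)\cdot y/|y|$, which vanishes at $u$. We obtain
$$
\rho(x)+s|y|=(\rho+\zeta)(x)\le(1+Cs^2)\mu(x).
$$
The choice $s=|y|/(2C\mu(x))$ gives~\eqref{eq:curv}. Part (b) follows.\qed

\section{Survival below the critical angle}\label{sec:survival}

The next proposition is the link between the shape and the competition. Its proof uses an averaged Busemann function, in the manner of Hoffman~\cite{H08} and Damron and Hanson~\cite{DH14}. In~\cite{ADS26}, the type~1 sites near the tip are handled by modifying the weights. Here we move the tip to the best of these sites instead.

\begin{proposition}\label{prop:survival}
Let $\cC\subseteq\R^d$ be a closed convex cone. Suppose that $\mu$ is differentiable at $u\neq0$, with a derivative $\rho$ that is negative on $\cC\setminus\{0\}$. Then type~2, started at the origin, survives with positive probability against type~1 started from $\cC\setminus\{0\}$.
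\end{proposition}

\begin{proof}
Let $z_n$ be independent of the weights, and uniform on a lattice cube of side about $n^{7/8}$ around $nu$. Put
$$
\beta_n(x):=\tilde T(0,z_n)-\tilde T(x,z_n),\quad\text{so that}\quad|\beta_n(x)-\beta_n(y)|\le\tilde T(x,y).
$$
Along a subsequence, $\beta_n$ converges in law to a field $\beta$ with all moments finite. A fixed shift changes the law of $z_n$ by $o(1)$ in total variation, so $\beta$ has stationary increments.

We have $\E\beta_n({\bf e}_i)=\E[h(z_n)-h(z_n-{\bf e}_i)]$. By telescoping and Lemma~\ref{lma:uniform}, replacing $h$ by $\mu$ changes this by $O(n^{3/4-7/8})$. Since $\mu$ is convex and differentiable at $u$, it follows that $\E\beta(x)=\rho(x)$.

The ergodic theorem of Boivin and Derriennic~\cite{BD91} applies to every field on $\Z^d$ with stationary increments in $L^p$, $p>d$. It states that, almost surely, $\beta(x)=\varrho(x)+o(|x|)$, where the linear functional $\varrho$ is the conditional mean of $\beta$ given the invariant $\sigma$-field. Since $\beta(x)$ is stochastically dominated by $\tilde T(0,x)$, we have $\varrho\le\mu$. Since $\E\varrho(u)=\rho(u)=\mu(u)$, we have $\varrho(u)=\mu(u)$ almost surely. Differentiability at $u$ then forces $\varrho=\rho$.

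Choose $c>0$ with $\rho(y)\le-3c|y|$ on $\cC$. Choose $m_0$ so large that each of the events
$$
\big\{\beta(y)<-2c|y|\text{ for all }y\in\cC\setminus B(m_0)\big\},\qquad\big\{T(0,\tilde0)\le cm_0,\ \xi_y\le c|y|\text{ for all }|y|>m_0\big\}
$$
has probability more than $0.9$. Let $m>m_0$. By weak convergence and averaging over $z_n$, there are arbitrarily distant deterministic points $z$ such that, with probability at least $0.8$, all lattice points $y\in\cC$ with $m_0<|y|\le m$ satisfy
$$
T(y,\tilde z)\ge\tilde T(y,z)-\xi_y>\tilde T(0,z)+c|y|\ge T(0,\tilde z).
$$
On this event, the point of $\cC\cap B(m)$ that minimizes $T(\cdot,\tilde z)$ lies in $B(m_0)$. So some deterministic $x\in\cC\cap B(m_0)$ is the minimizer with probability at least $p:=0.8/|B(m_0)\cap\Z^d|$.

Because $\cC$ is a convex cone, $x+(\cC\cap B(m-m_0))\subseteq\cC\cap B(m)$. Translate by $-x$, and let $w=z-x$. With probability at least $p$, the origin minimizes $T(\cdot,\tilde w)$ over $\cC\cap B(m-m_0)$. Every vertex on the geodesic from $0$ to $\tilde w$ is then $T$-closer to $0$ than to any other point of $\cC\cap B(m-m_0)$.

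Given $\ell$, take $m$ and then $z$ so large that the following holds with probability at least $1-p/2$: $\tilde w\notin B(\ell)$, and every vertex of $B(\ell+1)$ is $T$-closer to $0$ than to any point outside $B(m-m_0)$. Then type~2 captures a site outside $B(\ell)$ with probability at least $p/2$. Since $p$ does not depend on $\ell$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Let $\alpha<\pi/2$. Every functional close enough to $\rho_\theta$ is negative on $\cC_\alpha^\theta\setminus\{0\}$. The derivatives of $\mu$ are the exposed points of $\cA^*$, and by Straszewicz's theorem~\cite{S14} every extreme point is a limit of exposed points. By Proposition~\ref{prop:survival}, it therefore suffices to find directions $\theta'$ arbitrarily close to $\theta$ with $k(\theta')=0$. Theorem~\ref{thm:shape}(a) provides them for $d=2$, and Theorem~\ref{thm:shape}(b) for $d=3$.

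Now let $\theta$ be an axis or a main diagonal. The space that defines $k(\theta)$ is invariant under the lattice symmetries fixing $\theta$, and it does not contain $\rho_\theta$. These symmetries act irreducibly and non-trivially on $\theta^\perp$. Hence $k(\theta)$ is $0$ or $d-1$, and Theorem~\ref{thm:shape}(a) excludes the second value.
\end{proof}

\begin{remark}\label{rem:high}
Proposition~\ref{prop:long} holds in every dimension. Suppose that, for some $c>0$,
$$
\limsup_{|x|\to\infty}\PP\big(T(0,x)\le\mu(x)+|x|^c\big)<1/2.
$$
Then $\cA$ is differentiable, and so Theorem~\ref{thm:main}(b) holds for all $\theta$. Indeed, if $k(\theta)\ge1$, take $v\in\cK_t$ with $|v|>t^{\kappa-1}$ and $\kappa-1>1/c$, and let $x$ be a lattice point nearest to $v$. Gluing a witness for $v$ to the vertices $0$ and $x$ gives $T(0,x)\le\mu(x)+Ct$ with probability at least $1/2-o(1)$, a contradiction. We do not know how to prove the displayed bound.
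\end{remark}

\section{Non-survival for flat initial conditions}\label{sec:flat}

Enlarging the initial set of type~1 can only harm type~2, so it suffices to prove Theorem~\ref{thm:main}(a) for $\alpha=\pi/2$. The planar proof in~\cite{ADS26} rests on coalescence of geodesics, which is not known for $d\ge3$. We show instead that a surviving infection is thin, and then block it by raising boundedly many weights. This is in the spirit of~\cite{AP17,DH07}; see also~\cite{BDH} for a related result on infinite geodesics.

Let $H_t:=\{x\in\Z^d:x\cdot\theta\le t\}$. The {\bf territory} of $x\in H_t$ is
$$
\cE_t(x):=\big\{z\in\Z^d:T(x,z)<T(y,z)\text{ for all }y\in H_t\setminus\{x\}\big\},
$$
and we put $\cE_t(x)=\emptyset$ for $x\notin H_t$. The territories partition $\Z^d$, and each contains the geodesics from $x$ to its points. We must show that $\cE_0(0)$ is almost surely finite.

\subsection{Preliminary lemmas}

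The first lemma gives the origin some room by lowering weights along a geodesic, an idea from~\cite[Section~4.2]{ADS26}.

\begin{lemma}\label{lma:room}
If $\PP(|\cE_0(0)|=\infty)>0$, then $\PP(|\cE_t(0)|=\infty)>0$ for some $t>0$.
\end{lemma}

\begin{proof}
Fix $s<0$ outside the countable set $\theta\cdot\Z^d$, and fix $x_0\in H_s$. If $\cE_0(0)$ is infinite, then by K\H{o}nig's lemma it contains an infinite geodesic $(v_j)$ from the origin. By~\eqref{eq:slow}, this geodesic has infinitely many slow edges. So there is a deterministic finite set $U$ of edges such that, with positive probability, such a geodesic contains $U$, the edges of $U$ are slow, and $\delta_0|U|>T(x_0,0)$.

Resample the weights in $U$, and let $T'$ be the new metric, which has the same law as $T$. With positive probability, the above event occurs and all new weights are at most $\omega_{\min}+\delta_0$. The total decrease $D$ then exceeds $T(x_0,0)$, and so $T'(x_0,v_j)<T(0,v_j)$ for large $j$.

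Let $y\in H_s$, and consider a self-avoiding path from $y$ to $v_j$. If it avoids $U$, its new passage time exceeds $T(0,v_j)$. If it uses $U$, its new passage time is at least
$$
\min_wT(y,w)+T(0,v_j)-\max_wT(0,w)-D,
$$
where $w$ ranges over the endpoints of edges in $U$. This exceeds $T(0,v_j)$ for all $y$ outside a finite set that does not depend on $j$. So in the new configuration, finitely many territories $\cE_s(y)$ contain all the far vertices $v_j$, and one of them is infinite. Hence $\PP(|\cE_s(y)|=\infty)>0$ for some $y\in H_s$. Translate by $-y$ and take $t=s-y\cdot\theta>0$.
\end{proof}

\begin{lemma}\label{lma:linear}
For $t>0$ we have $\E|\cE_t(0)\cap B(n)|\le1+n/t$.
\end{lemma}

\begin{proof}
Integrate the identity $\sum_x\PP(0\in\cE_s(x))=1$ over $s\in[-n,0]$, and translate by $z=-x$. This gives
$$
n=\sum_{z\in\Z^d}\int_{z\cdot\theta-n}^{z\cdot\theta}\PP\big(z\in\cE_s(0)\big)\,ds.
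$$
A point $z\in B(n)\setminus\{0\}$ can belong to $\cE_t(0)$ only if $t<z\cdot\theta\le n$. Its range of integration then contains $[0,t]$, where $\cE_s(0)\supseteq\cE_t(0)$. So its term is at least $t\,\PP(z\in\cE_t(0))$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(a)}

By Lemma~\ref{lma:room}, it suffices to fix $t>0$ and show that $\cE:=\cE_t(0)$ is almost surely finite. Suppose that $p:=\PP(|\cE|=\infty)>0$. We use two observations about raising weights.
\begin{enumerate}[\quad(i)]
\item A site of $\cE$ stays in $\cE$ if no weight on its geodesic from $0$ is raised.
\item If only edges with both endpoints in $\cE$ are raised, then $\cE$ cannot grow. This is because the geodesic from $H_t\setminus\{0\}$ to a site outside $\cE$ avoids $\cE$.
\end{enumerate}

Let $\Gamma_j:=\{x\in\Z^d:\|x\|_\infty=j\}$. For large $n$, let $A$ be the component of $0$ in $\cE\cap[-2n,2n]^d$. By Lemma~\ref{lma:linear}, there is a $C_0$ such that $\PP(|\cE|=\infty,\ |A|\le C_0n)\ge p/2$ for all $n$. Put $L=\lceil8C_0\rceil$. Call a vertex {\bf bad} if an edge of weight more than $b$ lies within distance $L+1$ of it. Badness has a finite range of dependence, and there are at most $e^{Cn}$ connected sets that contain $0$ and have at most $C_0n$ vertices. So we may fix $b$, with $\PP(\omega_e>b)$ small but positive, such that with probability tending to one none of these sets contains more than $n/4$ bad vertices.

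Call $j\in[n,2n)$ {\bf good} if $|A\cap(\Gamma_j\cup\Gamma_{j+1})|\le L$ and $A\cap\Gamma_j$ has no bad vertex. With probability at least $p/3$, the set $\cE$ is infinite and at least $n/2$ indices are good. Choose $\delta>0$ with $p':=\PP(\omega_e>b+\delta)>0$, and an integer $N$ with $N\delta>2Lb$. Averaging over all $(N+1)$-element sets of indices gives deterministic $n\le j_0<\cdots<j_N<2n$ such that
$$
\PP\big(|\cE|=\infty\text{ and }j_0,\ldots,j_N\text{ are good}\big)\ge c_0,
$$
where $c_0>0$ does not depend on $n$.

Let $F(\omega)$ be the set of edges that join $\Gamma_{j_i}$ to $\Gamma_{j_i+1}$ for some $i<N$ and have an endpoint in $A$. Let $F_0\subseteq F$ consist of those with both endpoints in $A$. On the event just displayed, $|F|\le m:=2dLN$, and all weights in $F_0$ are at most $b$. Let $\omega'$ be an independent copy of $\omega$, and let $\omega^U$ agree with $\omega'$ on $U$ and with $\omega$ elsewhere. With probability at least $c_0(p')^m$, the displayed event occurs and $\omega'_e>b+\delta$ for all $e\in F_0$. We work on this event. By (ii), $A(\omega^U)\subseteq A(\omega)$ for all $U\subseteq F_0$.

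We claim that in $\omega^{F_0}$ the territory of the origin does not reach $\Gamma_{j_N}$. Otherwise it contains a geodesic from $0$, stopped at its first vertex $z\in\Gamma_{j_N}$. This geodesic lies in $A(\omega)$ and uses at least $N$ edges of $F_0$, so it takes time at least $T(0,z)+N\delta$, where $T$ refers to $\omega$. On the other hand, $\Gamma_{j_N}$ is connected and contains at most $L$ points of $A(\omega)$. So at most $L$ edges within $\Gamma_{j_N}$ lead from $z$ to a vertex $z'\notin\cE(\omega)$. These edges have weight at most $b$ and are unchanged, and the geodesic from $H_t\setminus\{0\}$ to $z'$ is also unchanged. Thus type~1 reaches $z$ by time
$$
T(0,z')+Lb\le T(0,z)+2Lb<T(0,z)+N\delta.
$$
This contradiction proves the claim.

Let $U\subseteq F_0$ be minimal such that the territory in $\omega^U$ does not reach $\Gamma_{j_N}$. That territory is finite, and by (i) it reaches $\Gamma_n$. Let $e\in U$. In $\omega^{U\setminus\{e\}}$ the territory contains a geodesic from $0$, stopped at its first visit to $\Gamma_{j_N}$. By (i), this geodesic uses $e$, and its part before $e$ lies in $A(\omega^U)$. Hence $U\subseteq F(\omega^U)$.

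Let $D_n$ be the event that $\cE$ is finite, $\cE$ reaches $\Gamma_n$, and $|F|\le m$. We have shown that, with probability at least $c_0(p')^m$, some $U$ satisfies $\omega^U\in D_n$ and $U\subseteq F(\omega^U)$. For each deterministic $U$, the configuration $\omega^U$ has the law of $\omega$. Therefore
$$
c_0(p')^m\le\sum_U\PP\big(D_n,\ U\subseteq F\big)\le2^m\,\PP(D_n).
$$
The probability that $\cE$ is finite and reaches $\Gamma_n$ tends to zero as $n\to\infty$, while $c_0$, $p'$ and $m$ do not depend on $n$. This contradiction completes the proof.\qed

\end{document}
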